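\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{defn}{Definition}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\Qb{\overline{\mathbb Q}}
\def\bx{{\bf x}}
\def\bc{{\bf c}}
\def\hh{\widehat{h}}
\def\Lie{{\rm Lie}\,}

\title{On Heights of Points on Fermat Quotients and Values of the Incomplete Beta Function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The N\'eron--Tate height on a primitive factor of the Jacobian of
$y^n=x^{a_0}(1-x)^{a_1}$, restricted to the curve, is expressed in terms of
the coordinate $x$. Its minimum over all exponents and all non-trivial algebraic
points is shown to be $\frac16\log n+O(\log\log n)$. It follows that, apart from
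evident families, the normalized incomplete beta functions with rational
parameters take algebraic values at only finitely many algebraic points
altogether.
\end{abstract}

\section{Introduction}
Let $a,b$ be positive rational numbers such that none of $a$, $b$, $a+b$ is an
integer, and let $n$ be their least common denominator. Schneider \cite{S} proved
that $B(a,b)$ is transcendental, and Wolfart and W\"ustholz \cite{WW} found all
linear relations over $\Qb$ among such numbers. We consider the incomplete integral
and its normalization,
$$
B_x(a,b)=\int_0^x t^{a-1}(1-t)^{b-1}dt,
\qquad
I_x(a,b)=\frac{B_x(a,b)}{B(a,b)}.
$$
The function $I_x(a,b)$ is the distribution function of the beta law. For $a+b<1$
it is also the Schwarz--Christoffel map onto a triangle with angles $\pi a$ and
$\pi b$. At which algebraic points is it algebraic?

If $n=3,4,6$ the inverse of the Schwarz--Christoffel map is an elliptic function,
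and its division values give infinitely many such points. There is also the
identity $I_{1/2}(a,a)=1/2$. In general $B_x(a,b)$ is an abelian integral on a curve
$$
X:\quad y^n=x^{a_0}(1-x)^{a_1}.
$$
It comes from a factor $A$ of dimension $\varphi(n)/2$ of the Jacobian, called the
primitive factor. W\"ustholz' theorem \cite{W} reduces the question to finding the
points of $X$ whose images in $A$ are torsion.

For each single curve with $\dim A\geq 2$ these points are finite in number by
Raynaud's theorem \cite{Ra}. The explicit results known to us concern points which
are torsion in the whole Jacobian. Their study was begun by Coleman \cite{C1,C2}.
They were determined for Fermat curves by Coleman, Tamagawa and Tzermias \cite{CTT},
for hyperelliptic quotients of prime degree by Grant and Shaulis \cite{GS}, and for
$y^r=x^s+1$ with $r,s$ coprime by Arul \cite{A}. To be torsion in one factor is a
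weaker condition, and these results do not control it in general.

A stronger question asks for the points of small N\'eron--Tate height. Their
finiteness on each curve is the theorem of Ullmo \cite{U} and Zhang \cite{Z2}.
An effective version for Fermat curves of prime degree is due to K\"uhn and
M\"uller \cite{KM}, and uniform versions for curves of a given genus are due to
K\"uhne \cite{K} and Yuan \cite{Y}. All of these allow a finite set of exceptional
points, which they do not identify.

In this paper we answer both questions for all large $n$ and all exponents.
Let $H(x)$ be the N\'eron--Tate height of the image in $A$ of a point over $x$,
scaled so that it differs from the Weil height $h(x)$ by a bounded function.
It vanishes at $0,1,\infty$. If the triangle is isosceles it also vanishes at the
point corresponding to the middle of the base. For every other algebraic $x$, of any
degree, we prove (Theorem \ref{gap})
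\begin{equation}
H(x)\geq \frac16\log n-C\log\log n,
\label{intro1}
\end{equation}
where $C$ is an absolute effective constant. The coefficient $1/6$ is best possible.
For the Fermat curve of degree $n$ and genus $g$, and any point $P$ other than a cusp,
we obtain (Theorem \ref{fermat})
$$
\frac{9}{10}h(x)-C\log\log n\leq \frac{n^2}{g}\,\hh(P)-\log n\leq h(x)+C\log\log n .
$$

It follows from (\ref{intro1}) that, for $n$ larger than an absolute constant,
$$
1,\qquad B(a,b),\qquad B_x(a,b)
$$
are linearly independent over $\Qb$ for all algebraic $x$ other than the trivial
ones just listed (Theorem \ref{beta}). For instance the median of the beta law is then
transcendental unless $a=b$.

Let us explain where the term $\log n$ comes from, taking $n=p$ prime.
The height is a sum of logarithmic potentials on the $x$-line, one for each place.
At a cusp this sum is zero. There the $p$-adic potential is about $\log p$, and the
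archimedean one is a mean of digamma values which is about $-\log p$.
At an arbitrary point the $p$-adic potential can fall only to about $\frac12\log p$.
This is because its mass lies near the critical point of $x^{a_0}(1-x)^{a_1}$,
at radius about $p^{-1/2}$. On the other hand the archimedean potential is very
negative only extremely near the cusps. The product formula prevents the conjugates
of $x$ from gathering there. This use of the product formula goes back to Zagier's
work on numbers close to both $0$ and $1$ \cite{Za}. The inequality needed for it is
obtained by comparing $X$ with the curve in which one branch point has been moved to $x$.

The paper is arranged in the following way. Section 2 collects the facts which we
quote. In section 3 the curves and the function $H$ are defined. The local
potentials are estimated in section 4. They are combined into an expression for $H$ in
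section 5.1. The lower bound is proved in section 5.2 and is applied to the
incomplete beta function in section 5.3. The extremal example and the Fermat curve
are treated in sections 5.4 and 5.5. Section 6 indicates what is left open.

\section{Preliminaries}
All constants implied by $O(\ )$ are absolute and effectively computable.

\subsection{Digamma Function}
Let $\psi=\Gamma'/\Gamma$. For $0<s<1$ and an integer $N\geq 2$ set
$$
D(s)=\psi(1)-\frac{\psi(s)+\psi(1-s)}{2},
\qquad
\kappa(N)=\sum_{p|N}\frac{\log p}{p-1}.
$$
Then $D(s)=D(1-s)>0$ and
\begin{equation}
D(s)=\frac{1}{2s}+\frac{1}{2(1-s)}+O(1).
\label{D1}
\end{equation}
Gauss' multiplication formula and M\"obius inversion give
\begin{equation}
\frac{1}{\varphi(N)}\sum_{0<r<N,\ (r,N)=1}D\left(\frac rN\right)=\log N+\kappa(N).
\label{D2}
\end{equation}
For $n\geq3$ both $\kappa(n)$ and $n/\varphi(n)$ are $O(\log\log n)$.
Hence (\ref{D1}) and (\ref{D2}) imply
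\begin{equation}
\frac{n}{\varphi(n)}\sum_{0<r<n,\ (r,n)=1}\frac1r=\log n+O(\log\log n).
\label{D3}
\end{equation}
We also need the complex beta integral. For positive $\theta_i$ with
$\theta_0+\theta_1+\theta_2=1$,
\begin{equation}
Z(\theta):=\int_{\C}|t|^{2\theta_0-2}|1-t|^{2\theta_1-2}d^2t
=\pi\prod_{i=0}^2\frac{\Gamma(\theta_i)}{\Gamma(1-\theta_i)}.
\label{Z}
\end{equation}

\subsection{Heights and Metrics}
We represent a point $x$ of $\P^1$ by a non-zero vector $\bx=(x_0,x_1,x_2)$ with
$x_0+x_1+x_2=0$, proportional to $(x,1-x,-1)$. The points $0,1,\infty$ are
represented by
$$
\bc_0=(0,1,-1),\qquad \bc_1=(1,0,-1),\qquad \bc_2=(1,-1,0).
$$
Permutations of the indices act on $\P^1$ and permute these three points.

For a place $v$ of a number field $k$, let $|\ |_v$ extend the usual real or $p$-adic
absolute value of $\Q$, and set $\|\bx\|_v=\max_i|x_i|_v$.
Sums over places always carry the weights $[k_v:\Q_v]/[k:\Q]$, and $k$ is enlarged
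when necessary. We use the Weil height
$$
h(x)=\sum_v\log\|\bx\|_v,
$$
which differs from the usual one by at most $\log2$.

The following facts on adelic metrics can be found in \cite{Z1,CL,BR}.

\medskip\noindent
(i) A symmetric ample rigidified line bundle $\cal L$ on an abelian variety $A$ has
canonical metrics whose height is the N\'eron--Tate height. At an archimedean place
the curvature is translation invariant. At a place of good reduction the metric
is given by the extension of $\cal L$ to the abelian scheme.

\medskip\noindent
(ii) The pull back of $\cal L$ to a curve $X$ defines at each place a positive measure
on the complex or Berkovich curve $X^{\rm an}$. It vanishes on any open set where the
bundle has a section of constant non-zero norm. The norm of the bundle under a finite
map $X\to\P^1$ has the direct image measures. Its height at a point is the sum of the
heights of the points of the fibre.

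\medskip\noindent
(iii) A continuous semipositive adelic metric on ${\cal O}(1)$ over $\P^1$ is the same
as a family of functions $u_v(\bx)$ with $u_v(c\bx)=u_v(\bx)+\log|c|_v$, almost all equal
to $\log\|\bx\|_v$, subject to the corresponding continuity and positivity.
Its height is $\sum_vu_v(\bx)$. If $\mu_v$ is its measure, then $u_v(x,1-x,-1)$ is the
potential $\int\log|x-t|_v\,d\mu_v(t)$ up to an additive constant.

\subsection{Theorems of Raynaud and W\"ustholz}
We use two further theorems in section 5.

\medskip\noindent
(R) \cite{Ra} An irreducible curve in a complex abelian variety contains only finitely
many torsion points, unless it is a translate of an elliptic curve.

\medskip\noindent
(W) \cite{W} Let $G$ be a connected commutative algebraic group over $\Qb$, and let
$w\in\Lie G_\C$ satisfy $\exp w\in G(\Qb)$. If $w$ lies in a subspace $V$ defined over
$\Qb$, there is a connected algebraic subgroup $G'$ with $w\in\Lie G'_\C\subset V$.

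\section{Fermat Quotients}
\subsection{Definition}
By a \emph{type} we mean $\tau=(\alpha_0,\alpha_1,\alpha_2)\in(\Q/\Z)^3$ with
$\alpha_0+\alpha_1+\alpha_2=0$ and all $\alpha_i\neq0$.
Let $n\geq3$ be the order of $\tau$, $n_i$ the order of $\alpha_i$, and
$d=\gcd(n_0,n_1,n_2)$. Each prime divides at least two of the $n_i$ to the same power
as it divides $n$. Therefore
\begin{equation}
\prod_{i=0}^2\frac{n}{n_i}=\frac nd .
\label{nd}
\end{equation}

Write $\alpha_i=a_i/n$ and let $X$ be the smooth projective model of
$$
y^n=x^{a_0}(1-x)^{a_1}.
$$
The group of $n$-th roots of unity acts on $X$. The points over $0,1,\infty$ are called
cusps. Since $X$ is a quotient of the Fermat curve, differences of cusps are torsion
in the Jacobian $J$ \cite{Ro}.

Let $T$ be the set of triples $\theta=(\theta_0,\theta_1,\theta_2)$ of positive rational
numbers with sum $1$ which are congruent to $r\tau$ for some $r\in(\Z/n\Z)^\times$.
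Exactly one of $r$ and $-r$ gives such a triple, so $\sharp T=\varphi(n)/2$.
For $\theta\in T$ the function $y_\theta=x^{\theta_0}(1-x)^{\theta_1}$ generates the
function field of $X$ over that of $\P^1$, and
$$
\omega_\theta=\frac{y_\theta\,dx}{x(1-x)}
$$
is holomorphic. Each faithful character of the covering group occurs once in
$H^1_{dR}(X)$. The $\omega_\theta$ form a basis of the holomorphic part of the sum of
these eigenspaces.

The \emph{primitive factor} $A\subset J$ is the abelian subvariety corresponding to the
faithful characters. The space $H_1(A,\Q)$ has dimension one over $K=\Q(e^{2\pi i/n})$.
Thus $A$ has complex multiplication, and it has good reduction everywhere over a
suitable number field \cite{ST}.

\subsection{Height Function}
Let $e$ be a positive multiple of the idempotent of the faithful characters which lies
in the integral group ring and kills all differences of cusps. For a cusp $P_0$ define
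$$
j:X\longrightarrow A,\qquad j(P)=e[P-P_0].
$$
This map is equivariant and sends every cusp to $0$. Let $\cal L$ be the restriction to
$A$ of ${\cal O}(\Theta+[-1]^*\Theta)$, where $\Theta$ is a theta divisor of $J$.
It is invariant under the covering group, so $\hh_{\cal L}(j(P))$ depends only on $x(P)$.

\begin{defn}
For $P\in X(\Qb)$ and $x=x(P)$ we set
$$
H(x)=H_\tau(x)=\frac{n}{\deg j^*{\cal L}}\,\hh_{\cal L}(j(P)).
$$
\end{defn}

This does not depend on $e$, and $H(x)=0$ if and only if $j(P)$ is torsion.

We descend to the $x$-line by taking the product over the sheets of $x$, as is done for
the prime form in \cite{F} and \cite[\S5.2]{N}. Namely the norm of $j^*{\cal L}$ is a
power of ${\cal O}(1)$, and by (ii) of section 2.2 the induced metric on ${\cal O}(1)$ has
height $H$. Denote its probability measures by $\mu_v$. The $\omega_\theta$ are mutually
orthogonal, so at every archimedean place
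\begin{equation}
\mu_v=\frac{1}{\sharp T}\sum_{\theta\in T}\mu_\theta,
\qquad
d\mu_\theta=Z(\theta)^{-1}|t|^{2\theta_0-2}|1-t|^{2\theta_1-2}d^2t .
\label{mu}
\end{equation}

\begin{defn}
A point of $\P^1$ is trivial for $\tau$ if it is $0$, $1$ or $\infty$, or if
$x_i=x_l$ and $\alpha_i=\alpha_l$ for some $i\neq l$.
\end{defn}

The function $H$ vanishes at trivial points. Indeed, if $\alpha_0=\alpha_1$ the curve
can be written as $y^n=x(1-x)$. The points over $x=1/2$ are ramification points of the
function $y$, which has degree two and has its poles at cusps.

\section{Local Potentials}
\subsection{Archimedean Places}
For $\theta\in T$ set
$$
u_\theta(\bx)=\int_\C\log|x_0+tx_2|\,d\mu_\theta(t)-D(\theta_2).
$$
Differentiating (\ref{Z}) in $\theta_0$ and in $\theta_1$, with
$\theta_2=1-\theta_0-\theta_1$, we get
\begin{equation}
u_\theta(\bc_i)=-D(\theta_i),\qquad i=0,1,2.
\label{cusp}
\end{equation}
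The density of $\mu_\theta$ with respect to spherical area lies in $L^q$ for some
$q>1$, so $u_\theta$ is continuous. It is therefore determined by $\mu_\theta$ and
(\ref{cusp}). Consequently it is unchanged if the indices of $\theta$ and $\bx$ are
permuted simultaneously. We write $\theta_{\max}$ and $\theta_{\min}$ for the largest and
the smallest entry of $\theta$.

\begin{lemma}\label{arch}
(i) If $\{i,l,m\}=\{0,1,2\}$ and $x_0x_1x_2\neq0$, then
$$
u_\theta(\bx)\geq -D(\theta_i)+
\frac{\theta_m\log|x_l|+\theta_l\log|x_m|}{\theta_l+\theta_m}.
$$
(ii) $u_\theta(\bx)\leq\log\|\bx\|-D(\theta_{\max})+O(1)$.

\smallskip\noindent
(iii) If $\theta_{\min}\geq\varepsilon$, then
$u_\theta(\bx)\geq\log\|\bx\|-C(\varepsilon)$, where $C(\varepsilon)$ is effective and
depends only on $\varepsilon$.
\end{lemma}

\begin{proof}
(i) We may take $i=1$ and $\bx=(x,1-x,-1)$. By the substitution $t\mapsto xt$,
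$$
d\nu=Z(\theta)^{-1}|x|^{2\theta_2}|t|^{2\theta_0-2}|x-t|^{2\theta_1-2}d^2t
$$
is a probability measure. Jensen's inequality gives
$$
0\leq\int\log\frac{d\mu_\theta}{d\nu}\,d\mu_\theta
=2(1-\theta_1)\bigl(u_\theta(\bx)-u_\theta(\bc_1)\bigr)-2\theta_2\log|x|.
$$
Together with (\ref{cusp}) this is the assertion.

\smallskip\noindent
(ii) We may assume $\theta_2=\theta_{\max}\geq1/3$. On $|t|\geq2$ the density of
$\mu_\theta$ is a constant multiple of $|t|^{-2-2\theta_2}$, up to a factor between $4/9$
and $4$. Hence the mean of $\log|t|$ over this region is $O(1)$. Now use
$$
\log|x_0+tx_2|\leq\log\|\bx\|+\log(1+|t|).
$$

\noindent
(iii) Let $[\ ,\ ]\leq1$ be the chordal distance. The spherical density of $\mu_\theta$
is proportional to $\prod_i[t,\bc_i]^{2\theta_i-2}$, and this product is at least $1$.
Since $(2-2\varepsilon)(1+\varepsilon)<2$, the density is bounded in $L^{1+\varepsilon}$
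in terms of $\varepsilon$. By H\"older's inequality $\int\log[x,t]\,d\mu_\theta(t)$ is
bounded in terms of $\varepsilon$, and so is $D(\theta_2)$. It remains to note that
$$
\log|x_0+tx_2|\geq\log[x,t]+\log\|\bx\|-\log2 .\qedhere
$$
\end{proof}

\subsection{Finite Places}
Let $v$ lie over $p$. We work over $\C_p$ and often drop the index $v$.
For $\theta\in T$ set
$$
L(\bx)=\theta_0x_1-\theta_1x_0,
\qquad
N_v(\bx)=\max\left(|L(\bx)|_v,\ |d|_v^{-1/2}\|\bx\|_v\right).
$$
Changing $\theta$ in $T$, or permuting the indices, multiplies $L$ by a $p$-adic unit modulo
linear forms with $p$-integral coefficients. So $N_v$ is not affected by these changes.
We have
\begin{equation}
N_v(\bc_i)=|n_i|_v^{-1},
\label{Ncusp}
\end{equation}
and $N_v(\bx)=\|\bx\|_v$ if $p\nmid n$.

\begin{prop}\label{finite}
Up to an additive constant, the local function of $H$ at $v$ is
$\log N_v(\bx)+r_v(x)$, where $r_v=0$ if $p\nmid n$, and
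$$
-\frac{\log p}{p-1}\leq r_v(x)\leq0\qquad\hbox{if } p\,|\,n.
$$
\end{prop}

The disc around the critical point which occurs in the proof is familiar from the
stable reduction computed by Coleman and McCallum \cite{CM}. We do not need the stable
model. The next lemma suffices, and it applies to all $p$ including $2$.

\begin{lemma}\label{exact}
Let $V\subset X^{\rm an}$ be a connected affinoid on which every $\omega_\theta$,
$\theta\in T$, has an analytic primitive. Then the measure of $j^*{\cal L}$ vanishes on
the interior of $V$. In particular it vanishes on every open disc in $X^{\rm an}$.
\end{lemma}

\begin{proof}
By assumption there is an analytic map $F:V\to\Lie A$ whose differential is the pull back
of the invariant $\Lie A$-valued form. It is bounded. So for large $s$ the map
$\exp(p^sF)$ is analytic with values in the kernel of reduction of $A$.
The map $p^sj-\exp(p^sF)$ has zero differential and is therefore constant.
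Thus $j(V)$ lies in finitely many residue classes of $A$, and by connectedness in one.
On a residue class a local generator of the integral model of $\cal L$ has norm $1$,
which proves the first assertion. An open disc is exhausted by closed discs on which
the $\omega_\theta$ have primitives.
\end{proof}

\begin{proof}[Proof of Proposition \ref{finite}]
Suppose $p\nmid n$. Each residue disc of $\P^1$ contains at most one branch point, and the
exponents are $p$-integral. Its inverse image is therefore a union of open discs.
By Lemma \ref{exact}, $\mu_v$ is the Dirac measure at the Gauss point, whose potential is
$\log\|\bx\|$.

Suppose $p\,|\,n$. After a permutation we have
$|\theta_1|=|\theta_0+\theta_1|=|n|^{-1}$, and
$\delta:=|d|^{-1}=\max(1,|\theta_0|)$. Put
$$
x_*=\frac{\theta_0}{\theta_0+\theta_1},\qquad R=\delta^{1/2}|n|<1,
\qquad \Delta=\{|x-x_*|\leq R\}.
$$
Then $|x_*|\leq\delta|n|\leq1$ and $|1-x_*|=1$. For $\bx=(x,1-x,-1)$ we have
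\begin{equation}
L=-(\theta_0+\theta_1)(x-x_*),\qquad
\frac{y_\theta'}{y_\theta}=\frac{L}{x(1-x)},\qquad
N_v=\frac{\max(|x-x_*|,R)}{|n|}.
\label{LN}
\end{equation}
The last formula shows that $\Delta$ does not depend on $\theta\in T$.

We first prove that $\mu_v$ is supported in $\Delta$. Let $R'>R$ and $z=1/(x-x_*)$.
On analytic functions on the disc $|z|\leq1/R'$ consider the operator
$$
M=\frac{x(1-x)}{L}\frac{d}{dx}
=\frac{(1+x_*z)\bigl((1-x_*)z-1\bigr)}{\theta_0+\theta_1}\,z\frac{d}{dz}.
$$
Its norm is at most
$$
\max\left(|n|,\ \frac{|n|}{R'},\ \frac{\delta|n|^2}{R'^2}\right)<1 .
$$
The function $1/L$ is a constant multiple of $z$. Hence
$F=\sum_{s\geq0}(-M)^s(1/L)$ converges and satisfies $x(1-x)F'+LF=1$.
This means $\omega_\theta=d(y_\theta F)$. The meromorphic function $y_\theta F$ has no
poles, because $\omega_\theta$ has none. Lemma \ref{exact} applies to each component of the
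inverse image of the disc. Letting $R'$ decrease to $R$ we obtain the claim.

Next let $\varpi=p^{-1/(p-1)}$ and let $\Delta'\subset\Delta$ be an open disc of radius
$\varpi R$. We prove that $\mu_v(\Delta')=0$. Notice that if a function $f$ has a
logarithmic derivative which is analytic on $\Delta$ and bounded by $1/R$, then
$|f^{(s)}/f|\leq R^{-s}$ by induction on $s$. Since $|s!|\geq\varpi^s$, the Taylor series
of $f$ converges on $\Delta'$.

If $\delta>1$, then $R<|x_*|=\delta|n|$. So on $\Delta$ we have $|x(1-x)|=\delta|n|$ and
$|L|\leq\delta^{1/2}$. By (\ref{LN}) the remark applies to $f=y_\theta$, and the covering
splits over $\Delta'$. If $\delta=1$, then $\Delta=\{|x|\leq|n|\}$ and the remark applies to
$f=(1-x)^{\theta_1}$. Over $\Delta'$ the covering is then a union of copies of the one
given by $x^{1/n_0}$, where $p\nmid n_0$. In both cases the inverse image of $\Delta'$ is a
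union of open discs, and Lemma \ref{exact} gives $\mu_v(\Delta')=0$.

It follows that $\int\log|x-t|\,d\mu_v(t)$ equals $\log|x-x_*|$ for $x\notin\Delta$, and lies
between $\log(\varpi R)$ and $\log R$ for $x\in\Delta$. Comparison with (\ref{LN})
completes the proof.
\end{proof}

\section{Heights of Points}
\subsection{Expression of the Height}
Set
$$
u=\frac1{\sharp T}\sum_{\theta\in T}u_\theta,
\qquad
S(\tau)=\frac1{\sharp T}\sum_{\theta\in T}D(\theta_{\max}),
\qquad
\rho(x)=\sum_{v\nmid\infty}\log\frac{N_v(\bx)}{\|\bx\|_v}.
$$
By the definition of $N_v$,
\begin{equation}
\frac12\log d\leq\rho(x)\leq\log n.
\label{rho}
\end{equation}

\begin{prop}\label{expr}
For every algebraic point $x$,
$$
H(x)=\sum_{v|\infty}u(\bx)+\sum_{v\nmid\infty}\log N_v(\bx)+E(x),
$$
where $\kappa(n_i)-\kappa(n)\leq E(x)\leq\kappa(n_i)+\kappa(n)$ for each $i$.
\end{prop}

\begin{proof}
By (\ref{mu}) and Proposition \ref{finite} the formula holds with
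$E(x)=c+\sum_vr_v(x)$ for some constant $c$. We evaluate it at $\bc_i$, where $H$ vanishes.
By (\ref{cusp}), (\ref{D2}) and the symmetry of $D$, the first sum is
$-\log n_i-\kappa(n_i)$. By (\ref{Ncusp}) the second sum is $\log n_i$. Thus
$$
E(x)=\kappa(n_i)+\sum_v\bigl(r_v(x)-r_v(\bc_i)\bigr),
$$
and the bounds for $r_v$ give the result.
\end{proof}

\begin{prop}\label{twosided}
For algebraic $x\neq0,1,\infty$,
$$
\frac9{10}h(x)-O(\log\log n)\leq H(x)-\rho(x)+S(\tau)\leq h(x)+O(\log\log n).
$$
\end{prop}

\begin{proof}
The upper bound follows from Proposition \ref{expr} and Lemma \ref{arch} (ii).

Among the reduced fractions in $(0,1)$ with denominator $N$, consider the proportion of those
smaller than $\varepsilon$. It is zero if $N\leq1/\varepsilon$. It is always at most
$\varepsilon+2^{\omega(N)}/\varphi(N)$, where $\omega(N)$ is the number of prime factors.
So it tends to zero with $\varepsilon$, uniformly and effectively in $N$.
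We can therefore fix an absolute $\varepsilon>0$ such that, for every type, at most one tenth
of the elements of $T$ have $\theta_{\min}<\varepsilon$.

To these elements we apply Lemma \ref{arch} (i) with $\theta_i=\theta_{\max}$, and to the others
Lemma \ref{arch} (iii). Using $D>0$ and $\|\bx\|\geq|x_0|$ we get
$$
u(\bx)\geq\frac9{10}\log\|\bx\|+\sum_{i=0}^2w_i\log|x_i|-S(\tau)-O(1),
$$
where the $w_i\geq0$ depend only on $\tau$ and have sum $1/10$. By the product formula
$$
\sum_{v|\infty}\sum_iw_i\log|x_i|_v=-\sum_{v\nmid\infty}\sum_iw_i\log|x_i|_v
\geq-\frac1{10}\sum_{v\nmid\infty}\log\|\bx\|_v .
$$
Substituting these into Proposition \ref{expr} we obtain the lower bound.
\end{proof}

\subsection{The Lower Bound}
We now come to the main result.

\begin{theorem}\label{gap}
There is an absolute effective constant $C$ such that, for every type $\tau$ of order $n$ and
every algebraic $x$ which is not trivial for $\tau$,
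$$
H_\tau(x)\geq\frac16\log n-C\log\log n .
$$
\end{theorem}

For the proof we have to estimate $S(\tau)$. Consider the plane lattice
$$
\Lambda=\{\,b\in\Z^3\ |\ b_0+b_1+b_2=0,\ \ b/n \bmod\Z^3\hbox{ is a multiple of }\tau\,\}
$$
with the norm $|b|=\max|b_i|$. It has index $n$ in the lattice of all integer vectors with sum
zero. Let $m$ be the least norm of a vector $b\in\Lambda$ for which $b/n$ generates the same group as
$\tau$. Such a vector has no zero entry. Hence $m\geq2$, and $m=2$ implies that two of the
$\alpha_i$ are equal.

\begin{lemma}\label{lattice}
$\displaystyle S(\tau)\leq\frac{\log n}{m}+O(\log\log n)$.
\end{lemma}

\begin{proof}
For $\theta\in T$ let $b(\theta)\in\Lambda$ be obtained from $n\theta$ by subtracting $n$ from
a largest entry. These vectors are distinct, no two are opposite, and
$|b(\theta)|=n(1-\theta_{\max})<n$. By (\ref{D1}),
\begin{equation}
S(\tau)=\frac{n}{\varphi(n)}\sum_{\theta\in T}\frac1{|b(\theta)|}+O(1).
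\label{S}
\end{equation}
Let $b^*$ be a shortest non-zero vector of $\Lambda$. If $b(\theta)=rb^*$, then $r$ is an integer
prime to $n$ and $b^*/n$ generates the same group as $\tau$, so $|b^*|=m$.
By (\ref{D3}) such $\theta$ contribute at most $(\log n)/m+O(\log\log n)$ to (\ref{S}).

The other lattice points lie on lines parallel to $b^*$, whose spacing is comparable to
$n/|b^*|$. For $s\geq|b^*|$ the ball $|b|\leq s$ meets $O(s|b^*|/n)$ of these lines, not counting
the line through $0$. It meets each of them in $O(s/|b^*|)$ lattice points. So it contains
$O(s^2/n)$ lattice points outside $\Z b^*$. By partial summation the sum of $1/|b|$ over such
points with $|b|<n$ is $O(1)$. Their contribution to (\ref{S}) is $O(n/\varphi(n))$.
\end{proof}

The next lemma strengthens (\ref{rho}). It is needed when $d$ is small or $m=2$.

\begin{lemma}\label{hrho}
Let $x$ be algebraic and not trivial.

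\smallskip\noindent
(i) $h(x)+\rho(x)\geq\frac12\log d+\frac13\log(n/d)$.

\smallskip\noindent
(ii) If two of the $\alpha_i$ are equal, then $h(x)+\rho(x)\geq\log n-\log2$.
\end{lemma}

\begin{proof}
(i) We claim that, at every finite place and for every $i$,
$$
N_v(\bx)\geq|d|^{-1/2}\,|n_i/n|\,|x_i|.
$$
This is clear if $|n_i|=|n|$. Otherwise we may take $i=0$, and then $|n_0|=|d|$ and
$|\theta_1|=|n|^{-1}$. The claim follows from
$$
|\theta_1x_0|\leq\max(|L(\bx)|,|\theta_0x_1|)\leq|d|^{-1/2}N_v(\bx).
$$
Now the product formula for $x_i\neq0$ gives
$$
h(x)+\rho(x)=\sum_{v|\infty}\log\frac{\|\bx\|_v}{|x_i|_v}
+\sum_{v\nmid\infty}\log\frac{N_v(\bx)}{|x_i|_v}
\geq\frac12\log d+\log\frac n{n_i}.
$$
Average over $i$ and use (\ref{nd}).

\smallskip\noindent
(ii) Let $\alpha_0=\alpha_1$. Then $n_0=n$ and $L=\theta_0(x_1-x_0)$, so
$N_v(\bx)\geq|n|^{-1}|x_1-x_0|$ at every finite place. Since $x$ is not trivial,
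$x_1-x_0\neq0$. We repeat the last argument with $x_1-x_0$ in place of $x_i$, using
$|x_1-x_0|\leq2\|\bx\|$ at archimedean places.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
By Proposition \ref{twosided} and Lemma \ref{lattice},
\begin{equation}
H(x)\geq\frac9{10}\bigl(h(x)+\rho(x)\bigr)+\frac1{10}\rho(x)-\frac{\log n}{m}-O(\log\log n).
\label{low1}
\end{equation}
If $m=2$, Lemma \ref{hrho} (ii) shows that this is at least $\frac25\log n-O(\log\log n)$.
In general (\ref{low1}), (\ref{rho}) and Lemma \ref{hrho} (i) give
\begin{equation}
H(x)\geq\frac12\log d+\frac3{10}\log\frac nd-\frac{\log n}{m}-O(\log\log n).
\label{low2}
\end{equation}
If $m\geq8$, the main terms of (\ref{low2}) add up to at least
$(\frac3{10}-\frac18)\log n>\frac16\log n$.
Finally let $3\leq m\leq7$, and let $b$ be a vector as in the definition of $m$.
Then $n/n_i=\gcd(n,b_i)\leq7$, so $d\geq n/7^3$ by (\ref{nd}). The main terms add up to at least
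$(\frac12-\frac13)\log n-O(1)$.
\end{proof}

\begin{cor}\label{torsion}
There is an absolute effective $n^*$ such that, for all types of order $n\geq n^*$, the point
$j(P)$ is torsion only if $x(P)$ is trivial. There are only finitely many pairs $(\tau,x)$ with
$n\neq3,4,6$, $x$ not trivial for $\tau$, and $H_\tau(x)=0$.
\end{cor}

\begin{proof}
The first assertion is immediate from Theorem \ref{gap}. There are finitely many types with
$n<n^*$. If $n\neq3,4,6$, the curve $j(X)$ passes through $0$ and generates $A$, whose dimension
is at least two. So (R) applies to it.
\end{proof}

\subsection{Incomplete Beta Function}
Let $a,b$ be positive rational numbers with $a,b,a+b\notin\Z$, and let $\tau$ be the class of
$(a,b,-a-b)$. Its order $n$ is the least common denominator of $a$ and $b$. Besides
$0,1,\infty$ the trivial points are
$$
x=\tfrac12\ \hbox{ if } a-b\in\Z,\qquad
x=-1\ \hbox{ if } 2a+b\in\Z,\qquad
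x=2\ \hbox{ if } a+2b\in\Z .
$$

\begin{theorem}\label{beta}
(i) Let $n\geq n^*$ and let $x$ be algebraic and not trivial. Then $1$, $B(a,b)$ and $B_x(a,b)$ are
linearly independent over $\Qb$, for any path of integration.
In particular $I_x(a,b)$ is transcendental.

\smallskip\noindent
(ii) There is a finite set $\Sigma\subset\Qb$, independent of $a$ and $b$, such that the same
conclusion holds for all $n\neq3,4,6$ and all algebraic $x\notin\Sigma$.
\end{theorem}

\begin{proof}
Lift the path to a path on $X$ from a cusp $P_0$ to a point $P$. By Corollary \ref{torsion} it is
enough to show that a linear relation forces $j(P)$ to be torsion. This is a standard use of (W).

The form $\eta=x^{a-1}(1-x)^{b-1}dx$ on $X$ belongs to a faithful character. It has no residues and
is regular at $P_0$ and $P$. Its class is $j^*\ell$ for an eigenvector $\ell\in H^1_{dR}(A)$ of $K$,
defined over $\Qb$. Let $A^\natural$ be the universal vector extension of $A$, and regard $\ell$ as an
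invariant form on $A^\natural$. Lift $j$ to a map $\tilde\jmath$ into $A^\natural$, defined over $\Qb$ on an
affine open set containing $P_0$ and $P$. Then $\tilde\jmath^*\ell-\eta$ is the differential of a
rational function defined over $\Qb$ and regular at $P_0$ and $P$.

Integration along the path gives $w\in\Lie A^\natural_\C$ with
$$
\exp w=\tilde\jmath(P)-\tilde\jmath(P_0),\qquad \ell(w)\in B_x(a,b)+\Qb .
$$
Integration along a Pochhammer cycle gives a period $\lambda$ of $A^\natural$ with
$\ell(\lambda)\in\Qb^\times B(a,b)$.

Suppose that $c_0+c_1\ell(\lambda)+c_2\ell(w)=0$ with algebraic $c_i$ not all zero.
Then $(c_1,c_2)\neq0$. Apply (W) to the vector $(1,\lambda,w)$ and the group
${\mathbb G}_a\times A^\natural\times A^\natural$. We get a subgroup $G'$ whose Lie algebra contains this
vector and satisfies the relation. Let $A'$ be the image of $G'$ in $A\times A$.
Since $G'$ is a vector extension of $A'$, the map $A'^\natural\to A'$ factors through $G'$.
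The resulting map from $A'^\natural$ to ${\mathbb G}_a\times A^\natural\times A^\natural$ is the canonical one,
because ${\rm Hom}(A'^\natural,{\mathbb G}_a)=0$. Hence the non-zero class $(c_1\ell,c_2\ell)$ restricts to
zero in $H^1_{dR}(A')$.

This class is an eigenvector of $K$. So it also vanishes on the smallest $K$-stable abelian subvariety
containing $A'$, which is therefore proper. As $H_1(A\times A,\Q)\simeq K^2$, there is a non-trivial
relation $k_1\bar\lambda+k_2\bar w=0$ with $k_i\in K$ between the images of $\lambda$ and $w$ in
$\Lie A_\C$. Since $\bar\lambda$ is a non-zero period, $k_2\neq0$ and $\bar w\in H_1(A,\Q)$.
Thus $j(P)=\exp\bar w$ is torsion.
\end{proof}

Since $I_{1/2}(a,b)=1/2$ only for $a=b$, the statement on the median in the introduction follows
from (i).

\subsection{Example: the Type $(1,2,-3)/n$}
Let $n\geq4$, $\tau=(1,2,-3)/n$ and $x=1/3$, which is not trivial. We take $\bx=(1,2,-3)$ and
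$\theta=(1,2,n-3)/n$. Then $L(\bx)=0$, so
$$
\rho(x)=\frac12\log d\leq\frac12\log n .
$$
The vectors $r(1,2,-3)$ with $0<r<n/5$ and $(r,n)=1$ occur among the $b(\theta)$.
The terms with $r\geq n/5$ contribute at most $5$ to (\ref{D3}). Hence (\ref{S}) gives
$S(\tau)\geq\frac13\log n-O(\log\log n)$. By Proposition \ref{twosided} and Theorem \ref{gap},
$$
H_\tau(1/3)=\frac16\log n+O(\log\log n).
$$
Thus the minimum of $H_\tau(x)$ over all types of order $n$ and all non-trivial algebraic $x$
(more precisely, the infimum) is $\frac16\log n+O(\log\log n)$.

\subsection{Example: the Fermat Curve}
Consider the curve $U^n+V^n=1$, $n\geq4$, of genus $g=(n-1)(n-2)/2$, and put $x=U^n$.
Let $\hh(P)$ be the N\'eron--Tate height of $[P-P_0]$ for the principal polarization,
where $P_0$ is a cusp.

\begin{theorem}\label{fermat}
For every algebraic point $P$ other than a cusp, with $x=x(P)$,
$$
\frac9{10}h(x)-O(\log\log n)\leq\frac{n^2}{g}\,\hh(P)-\log n\leq h(x)+O(\log\log n).
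$$
In particular $\hh(P)\geq\frac12\log n-O(\log\log n)$. This is attained, up to the error term,
at the infinitely many points where $x\neq1$ is a root of unity.
\end{theorem}

\begin{proof}
Up to isogeny the Jacobian is the orthogonal sum of the primitive factors of the types killed by $n$,
one for each cyclic group generated by such a type. The contribution of a factor $A$ to $\hh$ is a
multiple of $H_\tau$. It is the height of a $\Q$-line bundle of degree $\dim A$ on the curve, while
$x$ has degree $n^2$. Therefore $(n^2/g)\hh(P)$ is the mean of $H_\tau(x)$ over the $2g$ types killed
by $n$. We take the mean of Proposition \ref{twosided} over these types.

The mean of $S(\tau)$ is the mean of $D(\theta_{\max})$ over all positive triples in
$\frac1n\Z^3$ with sum $1$. There are $O(s)$ such triples with $1-\theta_{\max}=s/n$.
So this mean is $O(1)$ by (\ref{D1}).

The mean of $\rho(x)$ is at most $\log n$ by (\ref{rho}). For the opposite bound let $p^f$ exactly divide
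$n$, and let $v|p$. Let $G$ be the group of all $n^2$ triples in $(\frac1n\Z/\Z)^3$ with sum zero.
For $1\leq s\leq f$ the condition
$$
|\alpha_0x_1-\alpha_1x_0|_v<p^{f-s+1}\|\bx\|_v
$$
does not depend on the representatives of $\alpha_0,\alpha_1$, and defines a subgroup $G_s$ of $G$.
One of $|x_0|_v$, $|x_1|_v$ equals $\|\bx\|_v$, say the latter. Then $(r,0,-r)/n$ lies in $G_s$ only if
$p^s|r$. So $G_s$ has index at least $p^s$. For each type $\tau\in G$,
$$
\log\frac{N_v(\bx)}{\|\bx\|_v}\geq\bigl(f-\sharp\{s\ |\ \tau\in G_s\}\bigr)\log p .
$$
Since $n^2/2g<3$, the mean of $\sharp\{s\,|\,\tau\in G_s\}$ over the types is at most $3/(p-1)$.
Summing over $v$, we see that the mean of $\rho(x)$ is at least $\log n-3\kappa(n)$.
\end{proof}

\section{Concluding Remarks}
We have shown that on a primitive factor of large order the images of the trivial points are separated
from those of all other algebraic points of the curve by a height gap of order $\log n$, and we have
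found the best coefficient. This determines the algebraic values of the normalized incomplete beta
function at non-trivial algebraic points, up to finitely many denominators.

We have not computed $n^*$ or the finite set $\Sigma$. Non-trivial exceptions do exist.
For example the point $(\sqrt[5]{4},\sqrt5)$ of $V^2=U^5+1$ is torsion (see \cite{A}), and this gives
$H_\tau(-4)=0$ for $\tau=(2,5,3)/10$. For an individual type there is a test without unspecified
constants. Apply Lemma \ref{arch} (i) with $\theta_i=\theta_{\max}$ to every $\theta\in T$ in the proof
of Proposition \ref{twosided}. This gives, for all algebraic $x\neq0,1,\infty$,
$$
H_\tau(x)\geq\frac12\log d-S(\tau)-\kappa(n)+\max_i\kappa(n_i).
$$
The right hand side is a finite sum of logarithms and digamma values.

It would be interesting to extend Theorem \ref{beta} to the values at several points.
This requires bounds for the height pairing between different points, which our argument does not give.

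\end{document}
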